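# The degree conjecture up to degree 3 for $L$-functions with character twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** The degree conjecture asserts that every function in the Selberg class has integer degree. It is known for degrees below 2. We prove it for all degrees up to 3, and in a right neighbourhood of 3, for functions whose twists by Dirichlet characters are entire and satisfy functional equations with the expected conductors. Nothing is assumed about the root numbers, and the $\Gamma$-factors and Euler factors may have the general shape allowed by Selberg's axioms. The proof rests on the analytic continuation of a double Dirichlet series built from the second moment of the twists.

## 1. Introduction

**1.1. The problem.** Every function $F(s)=\sum a(n)n^{-s}$ in the Selberg class $\mathcal S$ has a degree $d\ge0$, and the degree conjecture predicts that $d$ is an integer. The range $0<d<1$ was excluded by Richert [19], Bochner [1] and Conrey–Ghosh [4]. Kaczorowski and Perelli classified the functions of degree 1 in [12] and excluded $1<d<2$ in [14]. Their tools are nonlinear twists, above all the standard twist $\sum a(n)e^{-2\pi i\alpha n^{1/d}}n^{-s}$, whose finer structure is the subject of [15]. Oliver [17] recently extended the result for $1<d<2$ to positive $L$-data. We know of no result excluding a non-integer degree larger than 2.

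The $L$-functions of arithmetic can also be twisted by Dirichlet characters. The expectation that such twists stay in $\mathcal S$ goes back to Selberg [20]. Kaczorowski and Perelli conjectured in [13] that twisting by a primitive character of conductor $c$, coprime to the conductor of $F$, multiplies that conductor by $c^d$. See [16] for their results on twisted invariants in degree 2.

In degrees 2 and 3, twisted functional equations with prescribed $\Gamma$-factors and root numbers imply automorphy, by Weil [21] and Jacquet, Piatetski-Shapiro and Shalika [10]. These converse theorems start from a group $GL(n)$, so they do not address the integrality of the degree. For non-integer $d$ there is not even a natural candidate for the root numbers.

In this paper we show that, once the twists are available, there are no $L$-functions of degree $2<d<3$, nor of degree slightly larger than 3. We work with the second moment of the twists, in which the root numbers cancel. The resulting double Dirichlet series has two symmetries. One is the functional equation. The other interchanges $c$ and $c'$ in the relation $n-n'=cc'$. Together they continue the series holomorphically to a point where it is known to have a pole, unless $d=2$ or $d=3$.

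Two ideas are borrowed. The passage to the complementary modulus underlies the asymptotic large sieve of Conrey, Iwaniec and Soundararajan [5]. Continuation by reflections, local correction factors and Bochner's tube theorem come from the work of Bump, Friedberg, Hoffstein, Diaconu and Goldfeld on quadratic twists of automorphic $L$-functions; see [2], [6] and the survey [3]. In that theory the correction factors satisfy exact local functional equations. For non-integer $d$ we have no such factors, and the main new step is the construction, in Section 3, of approximate ones that suffice.

**1.2. Definitions and notation.** We write $s=\sigma+it$ and $\overline f(s)=\overline{f(\bar s)}$. The class $\mathcal S$ consists of the Dirichlet series $F(s)$ with the following properties:

- $a(n)\ll n^\varepsilon$ for every $\varepsilon>0$;
- $(s-1)^mF(s)$ is entire of finite order for some integer $m\geq 0$;
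- $\log F(s)$ is a Dirichlet series supported on prime powers, with coefficients $O(n^\theta)$ for some $\theta<1/2$;
- there is $\omega$ with $|\omega|=1$ such that
$$\gamma(s)F(s)=\omega\,\overline\gamma(1-s)\overline F(1-s),\qquad \gamma(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j),$$
where $Q,\lambda_j>0$ and $\Re\mu_j\ge0$.

The degree of the $\gamma$-factor $\gamma(s)$, and of $F$, is $d=2\sum\lambda_j$.

The letter $\chi$ denotes a primitive Dirichlet character, of conductor $c=c(\chi)$ and parity $\mathfrak a\in\{0,1\}$. We write $\chi=\prod_p\chi_p$, where $\chi_p$ is primitive of $p$-power conductor, and $\chi^{(p)}=\prod_{\ell\ne p}\chi_\ell$. In a pair $(p,\psi)$, the character $\psi$ is primitive of $p$-power conductor, possibly $\psi=1$.

**Definition 1.1.** A function $F\in\mathcal S$ of degree $d$ is *twistable* if there are $\gamma$-factors $\gamma_0,\gamma_1$ of degree $d$ and, for each pair $(p,\psi)$, a number $q_{p,\psi}>0$ and a power series $F_{p,\psi}(X)$ with constant term 1, such that the following conditions hold.

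(a) $F_{p,1}(p^{-s})$ is the $p$-th Euler factor of $F$. Apart from finitely many *exceptional* pairs, $q_{p,\psi}=c(\psi)^d$, and $F_{p,\psi}=1$ when $\psi\neq1$.

(b) For every $\chi$, the function
$$F_\chi(s)=\prod_pF_{p,\chi_p}\big(\chi^{(p)}(p)p^{-s}\big)$$
is entire, belongs to $\mathcal S$, and has the $\gamma$-factor $q_\chi^{s/2}\gamma_{\mathfrak a}(s)$, where $q_\chi=\prod_pq_{p,\chi_p}$.

Thus $F_\chi(s)$ is $\sum a(n)\chi(n)n^{-s}$ up to the Euler factors at a fixed finite set of primes, and $q_\chi\asymp c^d$. The root numbers of the $F_\chi$ are arbitrary.

**Remark 1.1.** This is how automorphic $L$-functions behave. If $\pi$ is a unitary cuspidal representation of $GL(n)$ over $\mathbb Q$, with $n\ge2$, and satisfies the Ramanujan conjecture at all places, then $L(s,\pi)$ is twistable. There are only finitely many exceptional pairs by the stability of local factors [11]. Holomorphic newforms, and the symmetric squares of the non-dihedral ones, give examples of degrees 2 and 3.

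Every $F_{p,\psi}$ is 1, or an Euler factor of $F$, or an Euler factor of one of finitely many twists. Hence all $F_{p,\psi}(X)$ are holomorphic for $|X|<1$, and we may fix $\theta\in[0,1/2)$ such that
$$F_{p,\psi}(X)\ne0\quad\text{for }|X|<p^{-\theta}\text{ and all }(p,\psi).\tag{1.1}$$

**1.3. Main results.**

**Theorem 1.** *Let $F\in\mathcal S$ be twistable of degree $d$, and let $\theta$ be as in (1.1). If*
$$d\le 3+\frac{1-2\theta}{300},$$
*then $d$ is an integer. In particular, there are no twistable functions of degree $2<d<3$.*

By the results quoted above, we may assume **from now on that $2<d\le3.1$**. We put
$$\delta=\tfrac1{10}\min(1-2\theta,\,d-2).$$
Consider the two involutions of $\mathbb C^2$
$$(u^*,w^*)=(-u,\,w+du),\qquad (u',w')=(u+w,\,-w).$$
Let $(u_0,w_0)$ be the image of $(u',w')$ under the first one, and let $(u_1,w_1)$ be the value of $(u_0,w_0)$ at the point $(u^*,w^*)$. Explicitly,
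$$u_0=-u-w,\qquad w_0=(d-1)w+du,$$
$$u_1=-w-(d-1)u,\qquad w_1=(d-1)w+d(d-2)u.$$

*In inequalities and in exponents of bounds, these variables stand for their real parts.* We define the convex tubes
$$\begin{aligned}
D_1&=\{w>1,\ w^*>1\},\\
D_2&=\{u>1,\ u'>1,\ w'<1+\delta\},\\
D_3&=\{u'>-\delta,\ 1<w'<1+\delta,\ w_0>1\},\\
D_4&=\{0<u_0<\delta,\ u_0+w_0>1,\ w'<1+\delta\},
\end{aligned}$$
and write $D^*$ for the image of $D$ under the first involution.

Given $f\in C_c^\infty(\mathbb R^\times)$, we shall define on $D_1$ a function $Z(u,w)$, see (2.2) and (3.1). It is a weighted sum over all $\chi$ of integrals of
$$W_\chi(u,t)=F_\chi\big(\tfrac{1+u}2+it\big)\,\overline{F_\chi}\big(\tfrac{1+u}2-it\big).$$

**Theorem 2.** *Let $F$ be twistable with $2<d\le3.1$.*

(i) *The function $(w-1)(w^*-1)(w_1-1)Z(u,w)$ extends holomorphically to the convex hull of $D_1\cup D_3\cup D_4^*$.*

(ii) *There is a holomorphic function $R$ on $D_4$ such that $Z-R\,\zeta(w_0)$ extends holomorphically from $D_3\cap D_4$ to $D_4$.*

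(iii) *For every sufficiently small $\tau>0$, one can choose $f$ so that $R\neq0$ at the point $u_0=\tau$, $w_0=1$.*

Theorem 1 will follow by comparing the pole given by (ii) and (iii) with the holomorphy in (i).

**Remark 1.2.** The degree conjecture for all of $\mathcal S$ is not proved here. Theorem 1 needs the twists, including those ramified at the exceptional primes, and it does not cover the case where some twist has a pole.

## 2. Second moments of the twists

In Sections 2–4, estimates are uniform on compact sets of the variables. The number $\eta>0$ is small, depends on the compact set, and may be decreased when necessary. Large primes are understood not to occur in exceptional pairs.

**2.1. Multipliers and the functional equation.** For a prime $p$ put
$$x=p^{-(1+u)/2},\qquad y=p^{-w},\qquad Y=y/p,\qquad z=1-Y,$$
$$h_\psi=\frac{c(\psi)^{-w}}{\varphi(c(\psi))},\qquad \varrho_{p,\psi}=\frac{q_{p,\psi}}{c(\psi)^{d}}.$$
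Symbols such as $x^*$, $x'$, $x_0$ denote the same quantities formed with the corresponding coordinates. For a Laurent series $V=\sum V[j]\xi^j$ attached to $p$, we use the submultiplicative norm
$$\|V\|=\sum_j|V[j]|\,p^{\eta|j|}.$$
Write
$$B_{p,\psi}(\xi;x)=F_{p,\psi}(\xi x)\overline{F_{p,\psi}}(\xi^{-1}x)=\sum_{\nu\ge0}b_\nu(\xi)x^\nu,\qquad \frac1{B_{p,\psi}(\xi;x)}=\sum_{\nu\ge0}\beta_\nu(\xi)x^\nu .$$
The Laurent polynomials $b_\nu,\beta_\nu$ involve only the $\xi^j$ with $|j|\le\nu$ and $j\equiv\nu\pmod 2$. For $\psi=1$ we have $b_2[0]=|a(p)|^2$.

For fixed $p$, both series converge in norm if $|x|p^\eta<p^{-\theta}$. For large $p$, the bound $a(p^j)\le p^{j\varepsilon/4}$ in absolute value shows that the coefficients of $1/F_{p,1}$ are at most $(2p^{\varepsilon/4})^j$. Hence
$$\|b_\nu\|,\ \|\beta_\nu\|\le p^{(\varepsilon+\eta)\nu}\qquad(p\ge p(\varepsilon)).\tag{2.1}$$

A *multiplier* is a family $M=(M_{p,\psi}(\xi))$ of Laurent series of finite norm with the following properties. For each $p$ there is a number $m_p$ such that $M_{p,\psi}=m_p$ for all but finitely many $\psi$. For large $p$ this holds for all $\psi\ne1$, and
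$$|m_p-1|+\|M_{p,1}-1\|\ll p^{-1-\eta}.$$
With $\xi_p=\chi^{(p)}(p)p^{-it}$, the product $M(\chi,t)=\prod_pM_{p,\chi_p}(\xi_p)$ is then bounded.

A *test function* is a continuous function $g(\mathfrak a,t)$ on $\{0,1\}\times\mathbb R$ with $g\ll(1+|t|)^{-b}$ for some $b>d/2$. It corresponds to a bounded function $f$ on $\mathbb R^\times$ by
$$f(r)=\frac1{4\pi}\sum_{\mathfrak a}\operatorname{sgn}(r)^{\mathfrak a}\int_{\mathbb R} g(\mathfrak a,t)|r|^{-it}\,dt,\qquad g(\mathfrak a,t)=\int_{\mathbb R^\times} f(r)\operatorname{sgn}(r)^{\mathfrak a}|r|^{it}\frac{dr}{|r|},$$
the second formula being used only for integrable $f$. We define
$$\mathcal Z(u,w;g,M)=\sum_\chi\frac{1}{c^w\varphi(c)}\int_{\mathbb R} g(\mathfrak a,t)\,W_\chi(u,t)\,M(\chi,t)\,\frac{dt}{2\pi}.\tag{2.2}$$
By Cauchy's inequality and Lemma A in the Appendix, the part of (2.2) with $c\asymp Q$ and $1+|t|\asymp T$ is
$$\ll Q^{1-w+\varepsilon}\,T^{d/2-b+\varepsilon}\qquad(u\ge0).$$
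Thus (2.2) converges absolutely, and uniformly on compact sets, for $u\ge0$ and $w>1$.

Let $\Delta_{\mathfrak a}(s)=\overline{\gamma_{\mathfrak a}}(1-s)/\gamma_{\mathfrak a}(s)$ and
$$G_u(\mathfrak a,t)=\Delta_{\mathfrak a}\big(\tfrac{1+u}2+it\big)\,\overline{\Delta_{\mathfrak a}}\big(\tfrac{1+u}2-it\big).$$
This is holomorphic for $|\Im t|<(1-u)/2$, and is $\ll(1+|t|)^{-du}$ by Stirling's formula. Apply the functional equation to both factors of $W_\chi$. The root numbers cancel, and we get
$$W_\chi(u,t)=q_\chi^{-u}G_u(\mathfrak a,t)W_\chi(-u,t).$$
Therefore, term by term,
$$\mathcal Z(u,w;g,M)=\mathcal Z\big(u^*,w^*;gG_u,\varrho^{-u}M\big)\qquad(u<1),\tag{2.3}$$
where $\varrho^{-u}M$ is the multiplier $(\varrho_{p,\psi}^{-u}M_{p,\psi})$.

**2.2. A sum over the rationals.** A family $(\widehat\Phi_\psi(\xi))_\psi$ determines a function on $\mathbb Q_p^\times$ by
$$\Phi(p^je)=\sum_\psi\psi(e)\widehat\Phi_\psi[j]\qquad(e\in\mathbb Z_p^\times).$$
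We call the $\widehat\Phi_\psi$ its *components*. Let $\Phi_p$ be the function with components
$$\widehat\Phi_{p,\psi}=h_\psi\, M_{p,\psi}(\xi)\,B_{p,\psi}(\xi;x).$$

**Lemma 2.1.** *For $u>1$ and $w>1$ we have*
$$\mathcal Z(u,w;g,M)=\sum_{r\in\mathbb Q^\times}f(r)\prod_p\Phi_p(r).$$

*Proof.* We have $W_\chi(u,t)M(\chi,t)/(c^w\varphi(c))=\prod_p\widehat\Phi_{p,\chi_p}(\xi_p)$. Moreover $\prod_p\sum_\psi\|\widehat\Phi_{p,\psi}\|<\infty$, so we may expand and rearrange freely. For rational $r>0$,
$$\prod_p\xi_p^{v_p(r)}=r^{-it}\prod_p\chi_p\big(rp^{-v_p(r)}\big).$$
The integral over $t$ turns $r^{-it}$ into $f(r)+\chi(-1)f(-r)$, and the sum over $\chi$ then factors over the primes. ∎

For $r\in\mathbb Z_p^\times$ let
$$\sigma_y(r)=\sum_{0\le i\le v_p(r-1)}y^i,$$
and let $\sigma_y(r)=0$ for the other $r$. By orthogonality, the $\psi$-component of $\sigma_y$ is $\sum_{p^i\ge c(\psi)}y^i/\varphi(p^i)$. This equals
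$$\widehat\sigma_{y,\psi}=h_\psi\Big(1+k_\psi\frac Yz\Big),\qquad k_1=\frac p{p-1},\quad k_\psi=1\ \ (\psi\ne1).$$
Hence
$$\Phi_p=\alpha_p\sigma_y+V_p,\qquad \alpha_p=m_pz,\tag{2.4}$$
where $V_p$ has the components
$$V_{p,\psi}=h_\psi\big(M_{p,\psi}B_{p,\psi}-m_p(z+k_\psi Y)\big).\tag{2.5}$$
Only finitely many of these are non-zero, and for large $p$ only $V_{p,1}$ can be. Put $\|V_p\|=\sum_\psi\|V_{p,\psi}\|$. The term $r=1$ in Lemma 2.1 is $f(1)\zeta(w)E$, where
$$E=\prod_p(1-y)\Phi_p(1)=\prod_p\big(\alpha_p+(1-y)V_p(1)\big).\tag{2.6}$$

**Lemma 2.2.** *Suppose that $w\ge0$, that $f$ is bounded, and that the functions $\Phi_p=\alpha_p\sigma_y+V_p$ satisfy*
$$|\alpha_p-1|+\|V_p\|\ll p^{-1-\eta}.\tag{2.7}$$
*Then $S=\sum_{r\ne1}f(r)\prod_p\Phi_p(r)$ converges absolutely, and uniformly where the hypotheses are uniform.*

*Proof.* Write $r=n/n'$ in lowest terms. For $p\nmid nn'$ we have $|\Phi_p(r)|\le(1+O(p^{-1-\eta}))(1+v_p(n-n'))$. By the divisor bound, these primes contribute $\ll|nn'|^\eta$. For $p\mid nn'$ we have $|\Phi_p(r)|\le\sum_\psi|V_{p,\psi}[v_p(r)]|$. The sum is therefore $\ll\prod_p(1+\|V_p\|)$. ∎

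**2.3. Crossing the line $w=1$.**

**Lemma 2.3.** *Let the test function $g$ and the multiplier $M$ depend holomorphically, with locally uniform bounds, on a parameter in a convex tube $\Omega$. Then $E$ is holomorphic on $\{u>0,\ w>0\}\times\Omega$. Moreover,*
$$\mathcal Z(u,w;g,M)-f(1)\zeta(w)E\tag{2.8}$$
*extends holomorphically to $\{u>0,\ w>0,\ u+w>1\}\times\Omega$.*

*Proof.* For $w>0$ and large $p$, formulas (2.4) and (2.5) give $\alpha_p=1+O(p^{-1-\eta})$ and $\|V_{p,1}-(B_{p,1}-1)\|\ll p^{-1-\eta}$. The constant term of $B_{p,1}-1$ is $O(p^{-1-u+\varepsilon})$, so (2.6) converges for $u>0$. Thus (2.8) is holomorphic on $\{u>0,\ w>1\}\times\Omega$.

If $u>1$ then (2.7) holds. By Lemmas 2.1 and 2.2, (2.8) extends as $S$ to $\{u>1,\ w>0\}\times\Omega$. Now apply Lemma B in the Appendix. ∎

## 3. Proof of Theorem 2

**3.1. Choice of the multiplier.** We need a multiplier which is symmetric under (2.3), and for which $\Phi_p$ stays under control as far as $w=-1$. Omitting the indices $p,\psi$ where convenient, put
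$$A=1+|a(p)|^2x^2y,\qquad T=\sum_{\nu\le2}\beta_\nu x^\nu+\sum_{\nu\ge3}\beta_\nu(xY)^\nu.$$
Define $A^*$ and $T^*$ in the same way with $x^*,y^*,Y^*$. The series $T$ equals $1/B$ when $z=0$, but for large $w$ it converges in a much wider range of $u$. We choose
$$M_{p,\psi}(u,w)=AA^*\Big\{\frac{1+\varrho^u}2+k_\psi\frac YzT+\varrho^uk_\psi\frac{Y^*}{z^*}T^*\Big\}.\tag{3.1}$$
Then
$$\varrho^{-u}M(u,w)=M(u^*,w^*).\tag{3.2}$$
For a non-exceptional pair with $\psi\ne1$, (3.1) equals $m_p=AA^*(1+Y/z+Y^*/z^*)$.

If $u\ge0$ and $w>1$, the quantities
$$|Y|,\quad |xY|,\quad |Y^*|\max(1,|x^*|^2),\quad |x^*Y^*|,\quad |x^2y|,\quad |x^{*2}y^*|$$
are all less than $p^{-2}$. By (2.1), $M(u,w)$ is then a multiplier. By (3.2), it is a multiplier throughout $D_1$.

Let $g$ correspond to $f\in C_c^\infty(\mathbb R^\times)$, and define
$$Z(u,w)=\mathcal Z\big(u,w;g,M(u,w)\big).$$
The series converges on the part $u\ge0$ of $D_1$. By (2.3) and (3.2) it also converges on the part $u\le0$, where
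$$Z(u,w)=\mathcal Z\big(u^*,w^*;gG_u,M(u^*,w^*)\big).\tag{3.3}$$
Hence $Z$ is holomorphic on $D_1$.

For the multiplier (3.1), formulas (2.4) and (2.5) become
$$\alpha_p=AA^*\Big(1+\frac{zY^*}{z^*}\Big),\qquad V_{p,\psi}=h_\psi AA^*\big(V^{(1)}+V^{(2)}+V^{(3)}\big),\tag{3.4}$$
where, with $B=B_{p,\psi}(\xi;x)$,
$$\begin{aligned}
V^{(1)}&=\tfrac12(1+\varrho^u)B-1,\\
V^{(2)}&=k_\psi Y\,\frac{TB-1}z=-k_\psi B\sum_{\nu\ge3}\beta_\nu x^\nu(Y+Y^2+\dots+Y^{\nu}),\\
V^{(3)}&=\frac{Y^*}{z^*}\big(\varrho^uk_\psi T^*B-z-k_\psi Y\big).
\end{aligned}$$
The denominator $z$ has disappeared. We take (3.4) as the definition of $\alpha_p$, $V_p$ and $\Phi_p$ outside $D_1$.

For $u>1$ and $w\ge0$, the quantities
$$|x|,\quad |x^2y|,\quad |x^{*2}y^*|,\quad |Y^*|\max(1,|x^*|^2),\quad |x^*Y^*|$$
are less than $p^{-1}$, and $|Y|\le p^{-1}$. On compact sets the strict inequalities hold with a power saving. Thus
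$$\text{(2.7) holds for } u>1,\ w\ge0.\tag{3.5}$$

**3.2. Switching the divisors.** For each place $v$ of $\mathbb Q$ let
$$\lambda_v(r)=|r-1|_v\,|r|_v^{-1/2},$$
and put $f'=\lambda_\infty^{w'}f$ and $\Phi_p'=\lambda_p^{w'}\Phi_p$. The product formula gives
$$f(r)\prod_p\Phi_p(r)=f'(r)\prod_p\Phi'_p(r)\qquad(r\in\mathbb Q^\times,\ r\ne1).\tag{3.6}$$

If $v_p(r)=j\ne0$, then $\lambda_p^{w'}=y^{|j|/2}$. On the units we have $\lambda_p^{w'}=y^{-v_p(r-1)}$, and since $y'=1/y$,
$$\lambda_p^{w'}\sigma_y=\sigma_{y'},\qquad\lambda_p^{w'}=(1-y)\sigma_{y'}+y .$$
Consequently $\Phi_p'=\alpha_p'\sigma_{y'}+V_p'$, where
$$\alpha'_p=\alpha_p+(1-y)V_p(1),\qquad 
V_p'=\begin{cases}yV_p(1)+\lambda_p^{w'}\,(V_p-V_p(1))&\text{on }\mathbb Z_p^\times,\\ \lambda_p^{w'}V_p&\text{elsewhere.}\end{cases}\tag{3.7}$$
On the units, $V_p$ is periodic modulo a fixed power of $p$, and so is $V'_p$. Hence $V'_p$ has finitely many components. For large $p$ it has only one, given by
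$$V'_{p,1}[0]=y\,V_{p,1}[0],\qquad V'_{p,1}[j]=y^{|j|/2}V_{p,1}[j]\quad(j\ne0).\tag{3.8}$$

We now show that the primed data have the same shape as the original ones. Let
$$\mathcal A=\{u'>-\delta,\ \ 0\le w'<1+\delta,\ \ u'+w'>1-\delta\}.$$
This set contains $D_3$, $D_4$ and the part $w\le0$ of $D_2$.

**Lemma 3.1.** *On $\mathcal A$, the numbers $\alpha_p'$ and the series $V'_{p,\psi}$ and $1/B_{p,\psi}(\xi;x')$ are holomorphic in $(u,w)$, and the series have finite norm. For large $p$,*
$$\alpha'_p=1+O(p^{-1-\eta}),\qquad\big\|V_{p,1}'-\big(B_{p,1}(\xi;x')-1\big)\big\|\ll p^{-1-\eta}.$$

*Proof.* On $\mathcal A$ we have $|y|\ge1$ and $H:=\max(1,|Y|)\le p^\delta$. Also $xy^{1/2}=x'$, and
$$H|x'|\le p^{-(1-3\delta)/2},\qquad \tfrac12(1-3\delta)>\max(\theta,\tfrac13).\tag{3.9}$$
Let $\Lambda=(d-2)w'+(d-1)u'$. Since $\Lambda=(d-2)(u'+w')+u'$ and $d-2\ge10\delta$, we have $\Lambda>8\delta$. From $u=u'+w'$ and $w^*=\Lambda+u'+w'$ we find
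$$|x^{*2}y^*|=p^{-1-\Lambda},\qquad |Y^*y|=p^{-1-\Lambda-u'},\qquad |x^*|^2=p^{u'+w'-1}.$$
It follows that
$$|Y^*y|\max(H,|x^*|^2)\le p^{-1-6\delta},\qquad |x^*Y^*|\,|y|^{1/2}\le p^{-1},\qquad |x|^2\le p^{-2+\delta}.\tag{3.10}$$
In particular $z^*$ is bounded away from 0.

For fixed $p$, the series in (3.4) are expansions in $x$, $xY$ and $x^*Y^*$, apart from finitely many terms. The passage to $V'_p$ multiplies the coefficient of $\xi^j$, $j\neq0$, by $y^{|j|/2}$, and acts on the finitely many constant terms by a linear map with entire coefficients. The resulting series converge in norm, because $H|x'|$ and $|x^*Y^*||y|^{1/2}$ are less than $p^{-\theta}$. This proves the first assertion.

Now let $p$ be large and $\psi=1$. We apply (3.8) to the three parts of (3.4), using (2.1). Take a monomial $x^\nu\xi^j$ with $\nu\ge1$, $|j|\le\nu$ and $j\equiv\nu\pmod2$. It is multiplied by a factor of modulus at most $|y|^{\nu/2}$, and *by exactly $y^{\nu/2}$ if $\nu\le2$*. Therefore:

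- The image of $V^{(1)}=B-1$ differs from $B(\xi;x')-1$ only in terms of degree $\nu\geq 3$. These have norm $\ll(|x'|p^{\varepsilon+\eta})^3$.
- All terms of $V^{(2)}$ have degree $\nu\geq 3$, so its image has norm $\ll(H|x'|p^{\varepsilon+\eta})^3$.

Both bounds are $\ll p^{-1-\eta}$ by (3.9).

For $V^{(3)}$, note that the factor attached to $\xi^j$ in (3.8) is at most $\mu(j)=|y|^{\max(1,|j|/2)}$, and that $\mu(i+j)\le\mu(i)|y|^{|j|/2}$. The series $B$ has bounded norm with the extra weights $|y|^{|j|/2}$. With the extra weights $\mu(j)$, the terms $\nu\le2$ of $T^*$ have norm $\ll|y|\max(1,|x^*|^2)p^{2(\varepsilon+\eta)}$, and the other terms have norm $O(1)$ by (3.10). Finally, $z+k_1Y=1+Y/(p-1)=O(1)$. So the image of $V^{(3)}$ has norm
$$\ll|Y^*y|\max(1,|x^*|^2)\,p^{2(\varepsilon+\eta)}\ll p^{-1-\eta}.$$

For the factor $AA^*$ we have $A^*=1+O(p^{-1-\eta})$ and $A=1+|a(p)|^2x'^2$. By (3.9), $|A-1|\,\|B(\xi;x')-1\|\ll p^{-1-\eta}$. This proves the estimate for $V'_{p,1}$.

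In particular,
$$yV_p(1)=V'_{p,1}[0]=|a(p)|^2x'^2+O(p^{-1-\eta}).$$
Dividing by $y$ and using (3.10), we get $V_p(1)\ll p^{-1-\eta}$. Also $\alpha_p=A+O(p^{-1-\eta})$ by (3.4) and (3.10). In (3.7) the two terms $|a(p)|^2x'^2$ cancel, and so $\alpha'_p=1+O(p^{-1-\eta})$. ∎

On the part $w'>0$ of $\mathcal A$ we define
$$M'_{p,\psi}=\frac{\alpha'_p\,\widehat\sigma_{y',\psi}+V'_{p,\psi}}{h'_\psi\,B_{p,\psi}(\xi;x')}.$$
By Lemma 3.1 this is a multiplier, with $m'_p=\alpha'_p/z'$. By construction, the local functions attached in Section 2.2 to $(u',w')$ and $M'$ are the $\Phi'_p$.

**3.3. Continuation from $D_1$ to $D_4$.** In order to use (3.3) as well, we now allow the test function to depend on $u$.

**Proposition 3.2.** *Let $g=g_u(\mathfrak a,t)$ be holomorphic in $(u,t)$ for $u>-1$ and $|\Im t|<(1+u)/2$. Suppose that it decreases faster than any power of $|t|$, uniformly for $u$ and $\Im t$ in compact subsets of this range. Let*
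$$Z=\mathcal Z(u,w;g_u,M(u,w))\qquad(u>0,\ w>1).$$
*Then $(w-1)Z$ continues holomorphically to $D_2$, and from there to $D_3$. Moreover, $Z-R\,\zeta(w_0)$ continues holomorphically from $D_3\cap D_4$ to $D_4$, where $R$ is the holomorphic function (3.13).*

*Proof.* Shifting the line of integration shows that $f$ and all its derivatives with respect to $\log|r|$ are
$$\ll\min(|r|,|r|^{-1})^{(1+u)/2-\varepsilon}.$$
On $\mathcal A$ we have $w'<1+u$. Hence $f'$ is bounded, and together with its derivatives it decays exponentially in $|\log|r||$.

For $w'>0$, the function $f'$ is smooth except at $r=1$, where it is $|\log r|^{w'}$ times a smooth function. A smooth dyadic piece with $|\log r|\asymp L\le1$ contributes $\ll L^{1+w'}\min(1,(L|t|)^{-3})$ to the transform $g'$ of $f'$. Summing over $L$, we get
$$f'(1)=0,\qquad g'(\mathfrak a,t)\ll(1+|t|)^{-1-w'}.\tag{3.11}$$

*The tube $D_2$.* By Lemma 2.1, (2.6) and (3.7), for $u>1$ and $w>1$ we have
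$$Z=f(1)\zeta(w)\prod_p\alpha'_p+S.\tag{3.12}$$
The product is holomorphic on $D_2\cup D_3\cup D_4$, by (3.5) and Lemma 3.1. On the part $w\ge0$ of $D_2$, the sum $S$ converges by (3.5) and Lemma 2.2. On the part $w\le0$ we have $u'>1$ and $w'\ge0$, so Lemma 3.1 gives (2.7) for the primed data. There $S$ converges by (3.6) and Lemma 2.2. Thus $S$ is holomorphic on $D_2$.

*The tube $D_3$.* On $D_2\cap D_3$ we have $u'>1$ and $w'>1$. By (3.6), (3.11) and Lemma 2.1,
$$S=\mathcal Z(u',w';g',M').$$
This series converges on the part $u'\ge0$ of $D_3$. On the part $u'\le0$, by (2.3), it equals
$$\mathcal Z(u_0,w_0;g_0,M_0),\qquad g_0=g'G_{u'},\quad M_0=\varrho^{-u'}M'.$$
Here $u_0\ge0$, $w_0>1$ and $g_0\ll(1+|t|)^{-1-w_0}$, so the series converges again. Thus $S$ continues to $D_3$.

*The tube $D_4$.* Here $1+w_0>2-\delta>d/2$. Hence $g_0$ is a test function and $M_0$ is a multiplier, both depending holomorphically on a point of $D_4$. Apply Lemma 2.3 with $\Omega=D_4$, and then set the two free variables equal to the coordinates $(u_0,w_0)$ of that point. We find that $S-R\,\zeta(w_0)$ continues to $D_4$, where
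$$R=f_0(1)E_0.\tag{3.13}$$
Here $f_0$ corresponds to $g_0$, and $E_0$ is the product (2.6) formed with $(u_0,w_0)$ and $M_0$. The first term in (3.12) is holomorphic on $D_4$, and the proposition follows. ∎

**3.4. Proof of (i) and (ii).** Assertion (ii) is Proposition 3.2 for our fixed $g$, which is entire and rapidly decreasing in horizontal strips.

By (3.3), the proposition also applies in the coordinates $(u^*,w^*)$, with the test function $gG_u$. Indeed, $G_u$ is holomorphic and of polynomial growth for $|\Im t|<(1+u^*)/2$. In these coordinates the roles of $w$ and $w_0$ are played by $w^*$ and $w_1$. Therefore $(w-1)(w^*-1)(w_1-1)Z$ continues holomorphically along the chain of convex tubes
$$D_3,\quad D_2,\quad D_1,\quad D_2^*,\quad D_3^*,\quad D_4^*,$$
in which consecutive members overlap. Lemma B gives (i).

**3.5. Proof of (iii).** Let $P_\tau$ be the point $u_0=\tau$, $w_0=1$, that is, $u'=-\tau$, $w'=1+d\tau$. It lies in $\mathcal A$ for $0\le\tau<\delta/d$, and in $D_4$ if also $\tau>0$.

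We first show that $E_0(P_\tau)\ne0$ for all small $\tau>0$. The product $E_0$ converges absolutely. The estimates in the proof of Lemma 2.3 show that its $p$-th factor is $1+O(p^{-1+\varepsilon})$, uniformly for $0\le\tau\le\delta/(2d)$. So it suffices to consider one prime at a time.

Let $\widehat\Phi'_{p,\psi}$ be the components of $\Phi'_p$. The $p$-th factor of $E_0(P_\tau)$ is
$$\Big(1-\frac1p\Big)\sum_\psi q_{p,\psi}^{\tau}\Big(\widehat\Phi'_{p,\psi}\,\frac{B_{p,\psi}(\xi;x_0)}{B_{p,\psi}(\xi;x')}\Big)[0].$$
The characters of conductor $p^j$ contribute $O(p^{-j})$ in total, so this expression is continuous in $\tau$. At $\tau=0$ we have $x_0=x'$ and $y'=1/p$. By (3.7), its value there is
$$(1-y')\Phi'_p(1)=\alpha_p'+(1-y')\,yV_p(1)=\alpha_p.$$
At $P_0$ we have $(u,w)=(1,-1)$ and $z=0$. Hence (3.4) gives
$$\alpha_p=\big(1+|a(p)|^2p^{-1}\big)\big(1+|a(p)|^2p^{1-d}\big)>0.$$
Thus $E_0(P_\tau)\ne0$ for all small $\tau>0$. Note that $E_0$ does not depend on $f$.

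Now fix such a $\tau$, so that in particular $0<d\tau<1$. As $f$ runs over the smooth functions with compact support in $(0,\infty)\setminus\{1\}$, so does $f'=\lambda_\infty^{1+d\tau}f$. For these functions $g'(0,t)=g'(1,t)$, and
$$f_0(1)=\frac1{4\pi}\int_{\mathbb R} g'(0,t)K(t)\,dt,\qquad K(t)=\sum_{\mathfrak a}\Big|\Delta_{\mathfrak a}\Big(\frac{1-\tau}2+it\Big)\Big|^2.$$
Suppose that $f_0(1)$ vanished for all such $f$. Then the Fourier transform of the tempered distribution $K$ would be supported at the origin, so $K$ would be a polynomial. But Stirling's formula gives $K(t)\asymp|t|^{d\tau}$ for large $|t|$, and $0<d\tau<1$. Hence $f_0(1)\ne0$ for some $f$, and Theorem 2 is proved. ∎

## 4. Proof of Theorem 1 and some remarks

**4.1. Proof of Theorem 1.** Suppose that $2<d\le3+(1-2\theta)/300$ and $d\neq3$. If $d>3$, then $\delta=(1-2\theta)/10$, so $d-3\le\delta/30$.

From the definitions one checks that
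$$w_0=(d^2-3d+1)\,w_1+d(d-1)(d-3)\,u_1.$$
The real point $P$ with $u_1=\delta/3$ and $w_1=1-\delta/6$ lies in $D_4^*$. At this point
$$w_0-1=-\frac\delta6+d(d-3)\Big(1-\frac\delta6+\frac{(d-1)\delta}3\Big).$$
This is negative for $d<3$. For $3<d\le3+\delta/30$ it is at most $-\delta/6+3.3\,\delta/30$, which is again negative. Hence $w_0<1$ at $P$.

Let $\tau>0$ be small. For small $\varepsilon>0$, the point $P_\tau+\varepsilon(P_\tau-P)$ has $w_0>1$ and lies in $D_3$. So $P_\tau$ belongs to the convex hull of $D_3\cup D_4^*$. By Theorem 2(i), the function
$$(w-1)(w^*-1)(w_1-1)Z(u,w)\tag{4.1}$$
is holomorphic at $P_\tau$, whatever $f$ is.

At $P_0$, where $(u,w)=(1,-1)$, we have
$$(w-1)(w^*-1)(w_1-1)=-2\,d\,(d-2)(d-3)\ne0.\tag{4.2}$$
So this polynomial does not vanish at $P_\tau$ for small $\tau$. Choose $f$ as in Theorem 2(iii). By Theorem 2(ii), the function (4.1) is unbounded as we approach $P_\tau$ inside $D_3\cap D_4$. This contradiction proves Theorem 1. ∎

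**4.2. Remarks.**

**1.** The degrees 2 and 3 escape through the zeros of (4.2). For $d=2$ we have $w^*=w_0$, and for $d=3$ we have $w_1=w_0$. In both cases the polar line $w_0=1$ is also a polar line coming from the other half of the chain of tubes.

**2.** The residue along $w_0=1$ contains $\sum|a(n)|^2n^{-1-u_0}$, up to a convergent Euler product. On that line, $u_0+u^*=-1$ if $d=2$, and $u_0+u_1=-1$ if $d=3$. This is the symmetry $s\mapsto1-s$ of the Rankin–Selberg convolution, as one expects for $GL(2)$ and $GL(3)$.

**3.** Both involutions preserve the form $w^2+duw+du^2$, which is positive definite exactly for $0<d<4$. In that range their product is a rotation of trace $d-2$. It is the rotation through $2\pi/m$ when $d=4\cos^2(\pi/m)$, as in Hecke's theory [8], and $d=1,2,3$ correspond to $m=3,4,6$. Thus $d=4$ appears to be the natural limit of the method. We have not been able to treat the rest of the interval $(3,4)$. That would require further reflections, while the multiplier $M'$ is available only for $u'>-\delta$.

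## 5. Appendix

The first lemma is the Lindelöf bound on average used in Section 2.1. The proof follows Ramachandra's reflection method [18].

**Lemma A.** *Let $F$ be twistable of degree $d$. For $Q,T\ge1$ and $\sigma\ge1/2$,*
$$\sum_{c(\chi)\le Q}\int_{-T}^T|F_\chi(\sigma+it)|^2\,dt\ll_\varepsilon\big(Q^2T+(QT)^{d/2}\big)(QT)^\varepsilon .$$

*Proof.* We may assume that $\sigma\le2$. Let $\|\cdot\|_2$ be the norm whose square appears on the left. Let $a_\chi(n)$ be the coefficients of $F_\chi$, and for $N$ a power of 2 put
$$L_N(s)=\sum_{N\le n<2N}a_\chi(n)n^{-s}.$$
Gallagher's large sieve [7] states that
$$\Big\|\sum_n b_n\chi(n)n^{-it}\Big\|_2^2\ll\sum_n|b_n|^2(n+Q^2T).$$
Write $n=n_1n_2$, where $n_1$ is composed of the primes occurring in exceptional pairs and $n_2$ is free of them. Then $a_\chi(n)=a_\chi(n_1)a(n_2)\chi(n_2)$, with $a_\chi(n_1)\ll n_1^\varepsilon$ uniformly in $\chi$. There are $O(N^\varepsilon)$ values of $n_1<2N$. Therefore, for bounded $\Re s_0$ and uniformly in $\Im s_0$,
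$$\|L_N(s_0+it)\|_2\ll N^{1/2-\Re s_0+\varepsilon}(N+Q^2T)^{1/2}.\tag{5.1}$$

Let $X=(QT)^{d/2}$ and
$$I(\kappa)=\frac1{2\pi i}\int_{(\kappa)}F_\chi(s+v)X^ve^{v^2}\frac{dv}v .$$
Since $F_\chi$ is entire of finite order, $F_\chi(s)=I(2)-I(-1-\sigma)$.

In $I(2)$ we expand $F_\chi$ into the blocks $L_N$, and move the line to $\Re v=\varepsilon$ for the blocks with $N\le X$. By (5.1) and Minkowski's inequality,
$$\|I(2)\|_2\ll X^{3\varepsilon}(X+Q^2T)^{1/2}.$$

In $I(-1-\sigma)$ we apply the functional equation and expand $\overline{F_\chi}(1-s-v)$ into blocks. For $-1\le\sigma_1=\Re(s+v)<1/2$, the factor $q_\chi^{1/2-s-v}\Delta_{\mathfrak a}(s+v)$ is holomorphic and $\ll X^{1-2\sigma_1}(1+|v|)^{O(1)}$. By (5.1), the $N$-th block contributes
$$\ll(X/N)^{1/2-\sigma_1}N^\varepsilon(N+Q^2T)^{1/2}.$$
We keep $\sigma_1=-1$ for $N>X$, and move to $\sigma_1=1/2-\varepsilon$ for $N\le X$. The point $v=0$ is not crossed. Summing over $N$ gives the same bound as for $I(2)$. ∎

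**Lemma B.** *Let $\Omega_1,\dots,\Omega_k$ be open convex tubes in $\mathbb C^n$, and let $H_i$ be holomorphic on $\Omega_i$. Suppose that, for each $i<k$, the set $\Omega_i\cap\Omega_{i+1}$ is non-empty and $H_i=H_{i+1}$ on it. Then a single holomorphic function on the convex hull of $\bigcup\Omega_i$ extends all the $H_i$.*

*Proof.* Bochner's theorem [9, Theorem 2.5.10] says that a function holomorphic on a connected open tube extends holomorphically to its convex hull. This settles $k=2$. In general, the hull of $\Omega_1\cup\dots\cup\Omega_i$ meets $\Omega_{i+1}$ in a convex set containing $\Omega_i\cap\Omega_{i+1}$. The two functions agree on this set by the identity theorem, and we conclude by induction. ∎
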